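\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\de}{\partial}
\newcommand{\rv}{\rho^\vee}
\newcommand{\xx}{\mathsf{x}}
\newcommand{\yy}{\mathsf{y}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\BA}{BA}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
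\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Quantum KdV opers from solutions of the Bethe Ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Masoero and Raimondo proved that the $Q$ functions of a quantum $\wh{\mf g}$-KdV oper, with $\mf g$ simply laced, solve the Bethe Ansatz equations. We prove the converse. For every coupling and every momentum, normalised to have dominant real part, the $Q$ functions give a bijection between the opers with trivial monodromy and the solutions of the Bethe Ansatz with the asymptotics of the ground state. For generic momentum, every non-degenerate solution with the correct growth and finitely many holes comes from an oper. It also follows that the additional singularities of the opers are automatically regular.
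\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The aim of this paper is to invert the construction by which Masoero and Raimondo \cite{MR} attach a solution of the Bethe Ansatz equations to a quantum $\wh{\mf g}$-KdV oper, where $\mf g$ is a simply-laced simple Lie algebra.

The ODE/IM correspondence began with the observation of Dorey and Tateo \cite{DT} that spectral determinants of anharmonic oscillators solve the Bethe equations of the quantum KdV model. Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ} produced further solutions by adding poles with trivial monodromy to the potential. They conjectured that the construction is \emph{complete}: every solution with the right analytic properties arises in this way. Feigin and Frenkel \cite{FF} found the opers which play the same role for a general Lie algebra; see also \cite{FH}. The passage from these opers to the Bethe equations was established in \cite{MRV} for the ground state and in \cite{MR,MR2} for higher states.

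Let $h$ be the Coxeter number of $\mf g$. Fix a coupling $k\in(0,1)$ and a momentum $r$ in the Cartan subalgebra $\mf h$, and put
\[
\kappa=1-k,\qquad \nu=\frac1{hk},\qquad q=e^{2\pi\ii k}.
\]
Let $f=\sum f_i$ be the principal nilpotent element, $e_\theta$ a highest root vector, and $f+\mf s$ a transversal space graded by height. We consider the operators
\begin{equation}\label{eq:oper}
\mc L=\de_t+f+V(z)+(z+\la z^{\kappa})e_\theta,\qquad z=e^t .
\end{equation}
Here $V$ is a rational $\mf s$-valued function, finite at $0$ and $\infty$, and $f+V(0)$ is conjugate to $f+r$. We denote by $\Op(r)$ the set of those $\mc L$ whose monodromy about each pole of $V$ is trivial, for every $\la$ and in every finite dimensional module. The \emph{ground state} is the operator with $V$ constant.

Our $k$ and $r$ are the $\hat k$ and $r-\rv$ of \cite{MR}, and $\Op(r)$ is the class defined by Assumptions 1, 2 and 4 of that paper, written in the coordinate $t$. We do not impose its Assumption 3, which prescribes the type of the poles. The set $\Op(r)$ depends only on the Weyl orbit of $r$. Hence no oper is lost if $r$ is taken \emph{dominant}, meaning that $\Re\alpha_i(r)\ge0$ for all simple roots.

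The main theorem of \cite{MR} states that, for generic parameters, certain connection coefficients $Q_i(\la)$ between $z=0$ and $z=\infty$ satisfy the $Q\wt Q$ system. This gives the Bethe equations
\begin{equation}\label{eq:bethe}
\prod_{j}e^{-2\pi\ii\,\omega_j(r)C_{ij}}\,
\frac{Q_j(e^{\ii\pi kC_{ij}}\la^*)}{Q_j(e^{-\ii\pi kC_{ij}}\la^*)}=-1
\qquad\text{whenever } Q_i(\la^*)=0,
\end{equation}
where $C$ is the Cartan matrix and $\omega_j$ are the fundamental weights. The asymptotics expected of a solution are
\begin{equation}\label{eq:asym}
Q_i(\la)=\big(\mathrm{const}_i+o(1)\big)\,\la^{-\omega_i(r)/\kappa}\,e^{M_i\Phi(\la)},
\qquad \la\to\infty,\quad|\arg\la|<\pi ,
\end{equation}
with non-zero constants. Here $(M_i)$ is the Perron--Frobenius vector of the Dynkin diagram and $\Phi$ is an explicit multiple of $\la^\nu$. When $\nu$ is an integer both formulas need a correction, given in Section \ref{sec:bethe}.

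Let $\BA(r)$ be the set of entire solutions of the Bethe Ansatz of finite order which satisfy \eqref{eq:asym}, modulo constant factors. Definition \ref{def:adm} says what a solution is when a numerator or denominator in \eqref{eq:bethe} vanishes. We prove the following statements for all simply-laced $\mf g$ and all $k\in(0,1)$.

\medskip\noindent\textbf{Statement 1.} For every dominant $r$ the map $\mc L\mapsto Q$ is a bijection from $\Op(r)$ onto $\BA(r)$ (Theorem \ref{thm:main}). The same holds for every generic $r$, dominant or not (Theorem \ref{thm:generic}).

\medskip\noindent\textbf{Statement 2.} A non-degenerate solution with finitely many holes and $\log Q_i=M_i\Phi+o(|\la|^{\min(\nu,1/\kappa)})$ satisfies \eqref{eq:asym}, after a shift of $r$ by a coweight. For generic $r$ it therefore comes from a unique oper with the shifted momentum (Theorem \ref{thm:holes}). For $k>1/h$ the growth condition follows from the Weyl law for the Bethe roots.

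\medskip\noindent\textbf{Statement 3.} An oper in $\Op(r)$ is determined by its Bethe roots, and all its singularities in $\C^*$ are regular (Corollary \ref{cor:regular}). This rules out the irregular singularities with trivial monodromy which were left aside in \cite[Section 4]{MR}. The rest of Assumption 3 cannot be imposed without losing solutions (Example \ref{ex:triple}).

\begin{remark}
The earlier completeness results known to us concern $\mf{sl}_2$. Conti and Masoero \cite{CM1,CM2} treat solutions with real roots, for $k>1/2$ and large momentum, conditionally on the existence of certain Puiseux series. Masoero and Ruzza \cite{MRu} treat $k=1/2$ and every momentum. Both works classify the two sides and compare the lists, whereas we reconstruct the oper from $Q$. A reconstruction of Marchenko type was proposed by Fioravanti and Rossi \cite{FR} for massive models of rank one.
\end{remark}

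\begin{remark}
We do not prove the Feigin--Frenkel conjecture itself, which concerns the states of the quantum model, and we do not count opers. Statement 1 shows that a state is described by an oper in $\Op(r)$, necessarily unique, if and only if its $Q$ eigenvalues belong to $\BA(r)$.
\end{remark}

\begin{remark}
Several tools are borrowed. The galleries of Section \ref{sec:prelim} are the group form of the $\Psi$-system of \cite{MRV}. They are closely related to Miura $q$-opers \cite{FKSZ}, fused flags \cite{ESV} and $q$-Wronskians \cite{KZ,Ze}. The use of Weyl solutions and the uniqueness argument follow classical inverse spectral theory \cite{BC,Yu}. The estimates at $z=0,\infty$ are a $\bar\de$ version \cite{MM} of the nonlinear steepest descent method \cite{DZ}, with the ground state as parametrix.
\end{remark}

\subsection*{Organization of the paper}
Sections \ref{sec:prelim} and \ref{sec:bethe} contain preliminaries and the definition of $\BA(r)$. Section \ref{sec:direct} treats the direct problem. Section \ref{sec:comparison}, the core of the paper, compares an arbitrary element of $\BA(r)$ with the ground state. The oper is reconstructed in Section \ref{sec:inverse}. Section \ref{sec:generic} deals with generic momenta and with holes.

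\section{Preliminaries}\label{sec:prelim}

Let $G$ be the simply connected group of $\mf g$, with its usual subgroups $H,N_\pm,B_\pm$. Elements of $G$ and $\mf g$ are measured in a fixed faithful module. Let $I$ be the set of nodes of the Dynkin diagram, and write $j\sim i$ for adjacent nodes. Let $v_i$ be a highest vector of the fundamental module $L(\omega_i)$, and $v_i^*$ the covector which extracts the coefficient of $v_i$. A point $bN_+\in G/N_+$ is identified with the vectors $bv_i$. Then $G/N_+$ is the part of its closure in $\bigoplus L(\omega_i)$ where no vector vanishes.

\subsection{The Coxeter plane}
Colour the diagram as $I=I_0\sqcup I_1$, with no edges inside a colour, and read the index of $I_m$ modulo $2$. For $m\in\Z$ let $m(i)\in\{m,m+1\}$ be such that $i\in I_{m(i)}$. Let $\dot s_m$ be the product over $i\in I_{m+1}$ of the images of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ in the $i$-th copy of $SL_2$. Put $\dot\sigma_0=1$ and $\dot\sigma_m=\dot\sigma_{m-1}\dot s_m$, and let $\sigma_m$ be the image of $\dot\sigma_m$ in the Weyl group. For a tuple $c=(c_i)$ indexed by one colour we write $\xx(c)=\prod e^{c_ie_i}$ and $\yy(c)=\prod e^{c_if_i}$.

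Fix $M_i>0$ with $\sum_{j\sim i}M_j=2\cos(\pi/h)M_i$, and set
\[
\gamma_{i,m}=M_ie^{-\ii\pi m/h},\qquad \ell_i=2M_i\sin(\pi/h).
\]
Define $X\in\mf h$ by $\omega_i(X)=\gamma_{i,0(i)}$. Since $\gamma_{i,m-1}+\gamma_{i,m+1}=\sum_{j\sim i}\gamma_{j,m}$, induction gives $(\sigma_m\omega_i)(X)=\gamma_{i,m(i)}$. Hence
\begin{equation}\label{eq:chamber}
\Re\,(\sigma_m\alpha_i)(e^{\ii\pi\vartheta/h}X)=
\begin{cases}
\ell_i\sin\big(\pi(m+1-\vartheta)/h\big),& i\in I_m,\\
\ell_i\sin\big(\pi(\vartheta-m)/h\big),& i\in I_{m+1}.
\end{cases}
\end{equation}
So $\Re(e^{\ii\pi\vartheta/h}X)$ lies in the open chamber of $\sigma_m$ for $m<\vartheta<m+1$. It follows that $\dot s_{m+1}\cdots\dot s_{m+h}$ is a reduced expression of the longest element. It also follows that, for $i\in I_m$ and $|\vartheta-m|<1$, the eigenvalue $e^{\ii\pi\vartheta/h}\gamma_{i,m}$ of $e^{\ii\pi\vartheta/h}X$ in $L(\omega_i)$ is simple and has strictly maximal real part.

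The Coxeter element $\sigma_2$ multiplies $X$ by $e^{2\pi\ii/h}$. By \cite{Ko} we may therefore scale $e_\theta$, as is done in \cite{MR}, so that $f+e_\theta$ is conjugate to $X$. All lifts of $\sigma_2$ are conjugate under $H$, so there is $g_0\in G$ with
\begin{equation}\label{eq:g0}
\Lambda:=f+e_\theta=\Ad(g_0)X,\qquad e^{-2\pi\ii\rv/h}g_0=g_0\dot\sigma_2 .
\end{equation}

\subsection{Galleries}
\begin{definition}
A \emph{gallery} is a sequence $F_m=b_mN_+$, $m\in\Z$, such that $b_{m-1}^{-1}b_m\in N_+\dot s_mN_+$.
\end{definition}

\begin{lemma}\label{lem:gallery}
\begin{enumerate}[(a)]
\item The map $g\mapsto(gv_i,v_i^*g^{-1})_{i\in I}$ is a closed embedding of $G$.
\item For a gallery and $m\in\Z$ there is a unique $K_m\in G$ with $F_{m+l}=K_m\dot s_{m+1}\cdots\dot s_{m+l}N_+$ for $0\le l\le h$. Its entries are polynomials in the vectors of $F_m$ and $F_{m+h}$.
\item A termwise limit of galleries in $G/N_+$ is a gallery.
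\end{enumerate}
\end{lemma}
\begin{proof}
(a) The map is an orbit map with trivial stabiliser. Its image consists of the points of $\overline{G/N_+}\times\overline{N_-\backslash G}$ all of whose pairings equal $1$, so it is closed.

(b) The word is reduced. Hence $F_m$ and $F_{m+h}$ have relative position $\dot s_{m+1}\cdots\dot s_{m+h}$, and they determine the intermediate terms. The group $G$ acts simply transitively on such pairs, and (a) gives the last claim.

(c) The set $N_+\dot s_mN_+$ is closed, being an orbit of a unipotent group.
\end{proof}

\subsection{Analytic tools}
We use the Phragm\'en--Lindel\"of and Lindel\"of theorems in the following form, referred to as (PL); see \cite{Le}. Consider a function which is holomorphic and of finite order near infinity in a sector. If it is $O(|\la|^a)$ on each of a dense set of rays, then it is so uniformly in smaller sectors. If it has finite limits on these rays, then the limits agree and the convergence is uniform in smaller sectors. By the minimum modulus theorem, (PL) applies to any quotient of entire functions of finite order which is holomorphic in the sector.

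For a $G$-valued function $R(y)$ put $R^\sharp(\xi)=\xi^{-\rv}R(\xi^h)\xi^{\rv}$.

\begin{lemma}\label{lem:sharp}
Let $R$ be holomorphic in a punctured neighbourhood of $0$ or of $\infty$. If $R^\sharp$ extends holomorphically to that point, so does $R$. In the second case $R(\infty)\in B_+$.
\end{lemma}
\begin{proof}
The value of $R^\sharp$ at the point commutes with the regular element $e^{2\pi\ii\rv/h}$, so it lies in $H$. Use the coordinates of the big cell $N_-HN_+$. The coordinate of $R$ attached to a root $\alpha$ is a function of $\xi^h$ which is $O(\xi^{\Ht\alpha+1})$ at $0$, respectively $O(\xi^{\Ht\alpha-1})$ at $\infty$. The claim follows since $|\Ht\alpha|\le h-1$.
\end{proof}

The group $G$ is the stabiliser of finitely many tensors over the faithful module. Fix $\eta\in(0,1/2)$ such that $1/\eta$ exceeds their degrees.

\begin{lemma}\label{lem:dbar}
Let $\mu:\C\to\mf g$ be smooth and zero for $|y|\le1$, with
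\begin{equation}\label{eq:mu}
\big|\Ad(|y|^{-\rv/h})\mu\big|\le\e/|y| .
\end{equation}
If $\e$ is small, there is $R:\C\to G$ with $\de_{\bar y}R=R\mu$ and $|(R^\sharp)^{\pm1}-1|\le C\e|\xi|^\eta$ for $|\xi|\geq1$. It depends holomorphically on $\mu$.
\end{lemma}
\begin{proof}
The equation reads $\de_{\bar\xi}R^\sharp=R^\sharp\mu'$ with $|\mu'|\le C\e/|\xi|$. The operator
\[
\mc Cu(\xi)=\frac1\pi\int u(\xi')\Big(\frac1{\xi-\xi'}+\frac1{\xi'}\Big)\,d^2\xi'
\]
inverts $\bar\de$, and maps functions bounded by $(1+|\xi|)^{\eta-1}$ to functions bounded by $C(1+|\xi|)^\eta$. So $R^\sharp=1+\mc C(R^\sharp\mu')$ is solved by a Neumann series. The equation for the inverse is solved likewise. By Liouville's theorem the two solutions are inverse to each other and $R^\sharp$ fixes the tensors defining $G$. By uniqueness $R^\sharp$ comes from a function $R$ of $y\ne0$, and Lemma \ref{lem:sharp} applies at $y=0$.
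\end{proof}

\section{Solutions of the Bethe Ansatz}\label{sec:bethe}

Put $\zeta=\la e^{\kappa t}$ and $w=\la e^{-kt}$. On the $t$-plane, cut along the half-lines $w\le-1$, let $p=e^{t/h}(1+w)^{1/h}$, so that $p^h=z+\zeta$. Let $S(t,\la)$ be the primitive of $p$ which for $|w|<1$ equals
\[
S=\sum_{l\ge0,\ l\ne\nu}\binom{1/h}{l}\frac{\la^le^{(1/h-kl)t}}{1/h-kl}+d_\nu\la^\nu t .
\]
Here $d_\nu=\binom{1/h}{\nu}$ if $\nu\in\Z$, and $d_\nu=0$ otherwise. For $\la>0$ define $\Phi(\la)=-\lim_{t\to-\infty}S(t,\la)$, and continue it analytically in $\log\la$. If $\nu\notin\Z$ then
\[
\Phi(\la)=\frac{\Gamma(-\nu)\Gamma(\nu-1/h)}{k\,\Gamma(-1/h)}\,\la^\nu .
\]
In all cases $\Phi(\la)=\la^\nu\big(\Phi(1)-k^{-1}d_\nu\log\la\big)$.

Given non-zero entire functions $Q_i$, $i\in I$, put
\begin{equation}\label{eq:Qm}
Q_{i,m}(\la)=e^{\ii\pi m\left(\omega_i(r)-d_\nu\gamma_{i,m}\la^\nu\right)}Q_i(e^{-\ii\pi km}\la),
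\qquad H_m=\prod_{i\in I}Q_{i,m(i)}^{\,\alpha_i^\vee}.
\end{equation}
Define tuples $a_m$ and $c_m$, indexed by $i\in I_{m+1}$, by
\[
a_{i,m}=\frac{\prod_{j\sim i}Q_{j,m}}{Q_{i,m-1}Q_{i,m+1}},\qquad c_{i,m}=\frac{Q_{i,m+1}}{Q_{i,m-1}} .
\]
For a meromorphic function $n_0:\C\to N_-$ let $n_m=n_{m-1}\yy(a_m)$ and $b_m=n_mH_m$. We have $a_{i,m}\alpha_i(H_{m-1})=c_{i,m}^{-1}$ and $a_{i,m}\alpha_i(H_m)=c_{i,m}$. A computation in $SL_2$ then gives
\begin{equation}\label{eq:step}
b_{m-1}^{-1}b_m=\yy(c_m^{-1})\prod_{i\in I_{m+1}}c_{i,m}^{\alpha_i^\vee}=\xx(c_m)\,\dot s_m\,\xx(c_m^{-1}).
\end{equation}
Thus $F_m=b_mN_+$ is a gallery which depends meromorphically on $\la$.

\begin{definition}\label{def:adm}
A tuple $Q=(Q_i)$ of non-zero entire functions \emph{solves the Bethe Ansatz} if $n_0$ can be chosen so that all the maps $F_m:\C\to G/N_+$ are holomorphic. It is \emph{admissible} if moreover the $Q_i$ have finite order and satisfy \eqref{eq:asym} on every ray with $|\arg\la|<\pi$. The set of admissible tuples, modulo multiplication of each $Q_i$ by a constant, is denoted by $\BA(r)$.
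\end{definition}

By Lemma \ref{lem:gallery} the elements $K_m$ of a solution are entire, and $n_0$ is unique up to an entire left factor. To compare the definition with \eqref{eq:bethe}, put
\[
\Theta_i=\frac{Q_{i,2}\prod_{j\sim i}Q_{j,-1}+Q_{i,-2}\prod_{j\sim i}Q_{j,1}}{Q_{i,0}} .
\]
Shifting all second indices by $m$ gives $\Theta_i(e^{-\ii\pi km}\la)$ times a function without zeros. We call $Q$ \emph{non-degenerate} if no zero of $Q_{i,0}$ is a zero of $Q_{i,\pm2}$, or of $Q_{j,\pm1}$ with $j\sim i$. If $Q$ is non-degenerate with simple zeros and $\nu\notin\Z$, then \eqref{eq:bethe} says exactly that all $\Theta_i$ are entire.

\begin{lemma}\label{lem:bethe}
If $Q$ solves the Bethe Ansatz, then all $\Theta_i$ are entire. The converse holds if $Q$ is non-degenerate.
\end{lemma}
\begin{proof}
For $i\in I_m$ let $u_{i,m}$ be the coefficient of $f_iv_i$ in $n_mv_i$. Then $u_{i,m}Q_{i,m}$ is entire and
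\begin{equation}\label{eq:QQ}
u_{i,m+2}-u_{i,m}=a_{i,m+1}.
\end{equation}
This is the $Q\wt Q$ system. It shows that $(a_{i,m-1}+a_{i,m+1})Q_{i,m-2}Q_{i,m+2}$ is entire, which is the first claim.

For the converse fix $\la_0$, and let $\mc Z$ be the set of pairs $(i,m)$ with $i\in I_m$ and $Q_{i,m}(\la_0)=0$. Put
\[
b_m'=b_m\prod_{(i,m)\in\mc Z}e^{c_{i,m+1}e_i}\prod_{(j,m+1)\in\mc Z}e^{-e_j/c_{j,m}} .
\]
The nodes which occur here are pairwise non-adjacent. We compute $(b'_{m-1})^{-1}b'_m$ from \eqref{eq:step}. At a node $j$ with $(j,m\pm1)\in\mc Z$ the singular factor in \eqref{eq:step} is cancelled. At a node $i$ with $(i,m)\in\mc Z$ the two new factors combine into
\[
\exp\Big(\big(c_{i,m-1}^{-1}+c_{i,m+1}\textstyle\prod_{j\sim i}c_{j,m}^{-1}\big)e_i\Big),
\]
which is holomorphic at $\la_0$ because $\Theta_i$ is entire. So all $(b'_{m-1})^{-1}b'_m$ are holomorphic at $\la_0$.

The singular part of $n_0^{-1}b_0'$ is a product of commuting matrices $\left(\begin{smallmatrix}Q&u\\0&1/Q\end{smallmatrix}\right)$ with $u(\la_0)\neq0$. A left factor in $N_-$ makes it holomorphic. This gives a suitable $n_0$ near $\la_0$. Two local choices differ by a holomorphic factor, by Lemma \ref{lem:gallery}. Since holomorphic $N_-$-bundles on $\C$ are trivial, there is a global choice.
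\end{proof}

We shall often use the normalised quantities
\[
\wh Q_{i,m}=Q_{i,m}\,e^{\gamma_{i,m}S},\qquad \wh b_m=b_m\exp(S\,\sigma_m^{-1}X),
\]
which depend on $t$ and $\la$. We form $\wh H_m$ and $\wh c_m$ from $\wh Q$. The $a_m$ do not change, $\wh b_m=n_m\wh H_m$, and \eqref{eq:step} holds with hats.

We have $S(t+2\pi\ii,q\la)=e^{2\pi\ii/h}(S+2\pi\ii d_\nu\la^\nu)$. Hence a family $Q_{i,m}$, $i\in I_m$, is of the form \eqref{eq:Qm} if and only if
\begin{equation}\label{eq:shiftQ}
\wh Q_{i,m+2}(t+2\pi\ii,q\la)=e^{2\pi\ii\omega_i(r)}\wh Q_{i,m}(t,\la).
\end{equation}
Consequently
\begin{equation}\label{eq:shift}
\wh b_{m+2}(t+2\pi\ii,q\la)=\mc M(\la)\wh b_m(t,\la),\qquad \mc M=n_{m+2}(q\la)e^{2\pi\ii r}n_m(\la)^{-1}.
\end{equation}
The function $\mc M$ does not depend on $m$. For a solution of the Bethe Ansatz it is entire, since it maps one holomorphic gallery to another.

\section{The direct problem}\label{sec:direct}

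In the estimates of Sections \ref{sec:direct}--\ref{sec:inverse}, $t$ stays in an arbitrary fixed horizontal strip.

\subsection{The flat metric}
Fix $\la\neq0$ and $\phi=\arg\la$, and give the $t$-plane the metric $|dS|$. A straight line has \emph{direction} $\vartheta$ if $\arg dS=\pi\vartheta/h$ along it. The \emph{turning points} $\tau$ are the solutions of $w=-1$, and $\Im\tau/\pi$ is the \emph{height} of $\tau$. Consecutive heights differ by $2/k>2$. The end $\Re t=-\infty$ is a point $o$ at finite distance. We call $o$ and the turning points the \emph{base points}.

A \emph{gap} is the horizontal strip between two consecutive turning points, of heights $\vartheta_1<\vartheta_2$. In a gap $S(o)=-\Phi(\la)$, for the branch with $|\arg\la-k\Im t|<\pi$. By the Schwarz--Christoffel formula $S$ maps the gap onto a polygon on the Riemann surface of $\log(S-S(o))$. Two of its sides are the cuts. They are segments from $o$ to the turning points, with directions $\vartheta_1+1$ and $\vartheta_2-1$ and length $L=\mathrm{const}\cdot|\la|^\nu$. The other two sides are rays from the turning points, with directions $\vartheta_1$ and $\vartheta_2$.

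In the coordinate $s=t-k^{-1}\log\la$ we have $dS=\la^\nu(e^s+e^{\kappa s})^{1/h}ds$. So we are dealing with a fixed flat surface $\Sigma$, which is dilated and rotated as $\la$ varies. We include $o$ in $\Sigma$.

Put $p_0=1+|z|^{1/(h+1)}$ and $P=(p_0+|p|)^{\rv}$, and let $\varrho$ be the distance to the nearest base point. Consider a family of straight segments or rays with $\la$ large and $|\zeta|\ge1/2$. We call it \emph{tame} if $V$ is bounded on it and $\varrho$ is at least a constant times the distance to the nearest endpoint. When a solution of the differential equation is evaluated ``at $o$'', we mean at a point with $|\zeta|\asymp1$.

\begin{lemma}\label{lem:wkb}
On a tame family, and in any given module, a $G$-valued solution of $\mc L\chi=0$ has the form $\chi=PUe^{-SX}U_0$. Here the matrix $U_0$ is constant on each segment and $U^{\pm1}$ is uniformly bounded.
\end{lemma}
\begin{proof}
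Let $V^j$, $j\ge1$, be the component of $V$ of height $j$. The gauge $p^{\rv}$ turns the equation into
\[
\de_S+\Lambda+p'p^{-2}\rv+\textstyle\sum_jp^{-j-1}V^j .
\]
By scaling, and by inspection near the base points and at infinity, $|p|\min(1,|1+w|)\asymp\varrho$. Hence for $\varrho\ge1$ the function $p'p^{-2}$ is $O(\varrho^{-1})$, while its $S$-derivative and the last sum are $O(\varrho^{-2})$. In that region $p_0=O(|p|)$, since $|p|^{h+1}=|z||1+w||p|$.

The element $e^{2\pi\ii\rv/h}$ fixes $\rv$, and by \eqref{eq:g0} it fixes no non-zero vector in the centraliser of $\Lambda$. So $\rv\in[\Lambda,\mf g]$, and a further gauge $(1+O(\varrho^{-1}))g_0$ gives
\begin{equation}\label{eq:levinson}
\de_S+X+O(\varrho^{-2}).
\end{equation}
After pieces of bounded length are removed at the ends, the error has small integral and Levinson's theorem \cite{Ea} applies. On the removed pieces the transport is bounded in the gauge $P$. This is clear where $\varrho\ge1$. Where $\varrho\le1$, the variable $t$ moves by $O(1/p_0)$ and the coefficients are $O(p_0)$ in the constant gauge $p_0^{\rv}$.
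\end{proof}

\subsection{The $Q$ functions}
Let $r$ be dominant and $\mc L\in\Op(r)$. Solutions are single valued on the $t$-plane minus the poles. Write $f+V(0)=\Ad(n_r)(f+r)$ with $n_r\in N_+$.

The spectrum of $f+V(0)-\omega_i(r)$ in $L(\omega_i)$ lies in the closed left half-plane. So a Volterra equation from $\Re t=-\infty$ gives a unique solution $\Xi_i$ of the dual equation with
\begin{equation}\label{eq:Xi}
e^{-\omega_i(r)t}\,\Xi_i(t,\la)\to v_i^*n_r^{-1},\qquad \Re t\to-\infty .
\end{equation}
The left side is a holomorphic function of $(z,\zeta)$ for small $z$ and all $\zeta$. For the ground state it is entire. The tuple $(\Xi_i)$ is a limit of solutions with initial values in $N_-\backslash G$ at points $t'\to-\infty$, so it lies in $N_-\backslash G$. We may therefore fix a $G$-valued solution $\chi$, entire in $\la$, with $\Xi_i=v_i^*\chi^{-1}$.

For $i\in I_m$, the Volterra equation for \eqref{eq:levinson} along rays of direction $m$ gives the subdominant solution
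\begin{equation}\label{eq:Psi}
\Psi_{i,m}=e^{-\gamma_{i,m}S}p^{\rv}\big(g_0\dot\sigma_mv_i+o(1)\big),\qquad\Re t\to+\infty,\quad|\Im t-\pi m|\le\pi .
\end{equation}
It is characterised by this behaviour on any one ray whose direction lies in $(m-1,m+1)$. The Volterra estimate is uniform for $|z|^k\ge C(1+|\la|)$. By Gronwall's inequality $\Psi_{i,m}$ and $\Xi_i$ are thus entire of finite order in $\la$. We define
\[
Q_{i,m}(\la)=\Xi_i\Psi_{i,m},\qquad i\in I_m .
\]
By \eqref{eq:g0} and uniqueness, \eqref{eq:shiftQ} holds. So these functions come from a tuple $Q=Q(\mc L)$.

\begin{proposition}\label{prop:direct}
The tuple $Q(\mc L)$ is admissible, and $n_0$ can be chosen so that $\chi b_mv_i=\Psi_{i,m(i)}$.
\end{proposition}
\begin{proof}
The tuple $(\Psi_{i,m(i)})_i$ is the limit of the solutions which equal the leading terms of \eqref{eq:Psi} at a point $t'\to\infty$ with $\Im t'=\pi(m+\frac12)$. So it is a point $F'_m$ of $G/N_+$. The points $F'_{m-1}$ and $F'_m$ share the vectors with $i\in I_m$. Their relative position therefore lies in the product of the copies of $SL_2$ at the other nodes. Its lower left entries are independent of $t$, and are not changed by removing the factors $e^{-\gamma S}p^{\rv}$. By \eqref{eq:Psi} on $\Im t=\pi m$ they equal $1$. So $(F'_m)$ is a gallery.

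Next let $\la\to\infty$ on a ray with $|\arg\la-\pi km|<\pi$. In the variable $u=t+\kappa^{-1}\log\la$ the operator tends to
\[
\mc L^B=\de_u+f+V(0)+e^{\kappa u}e_\theta ,
\]
and $\la^{\omega_i(r)/\kappa}\Xi_i$ tends to the corresponding solution $\Xi_i^B$. The height $m$ lies in a gap $(\vartheta_1,\vartheta_2)$, and the interval $(m-1,m+1)\cap(\vartheta_1+1,\vartheta_2-1)$ is not empty. Take a ray from $o$ with direction in this interval. For all but finitely many directions it stays away from the poles of $V$, because $(S-S(o))\la^{-1/h}\to\frac h\kappa e^{\kappa t/h}$ for bounded $t$. Dominated convergence in the Volterra equation on this ray gives $e^{\gamma_{i,m}S(o)}\Psi_{i,m}\to\Psi^B_{i,m}$. Hence
\begin{equation}\label{eq:Qlimit}
\la^{\omega_i(r)/\kappa}e^{-\gamma_{i,m}\Phi(\la)}Q_{i,m}(\la)\to\Xi^B_i\Psi^B_{i,m}.
\end{equation}
This is \eqref{eq:asym}, provided that the limits are not zero.

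The $\Psi^B_{i,m}$ form a gallery. Let $\pi_m$ be the Weyl group element giving the position of its $m$-th term relative to the flag $\Xi^B$. The shift of $u$ by $2\pi\ii/\kappa$ preserves this flag and shifts the gallery by two, so $\pi_{m+2}=\pi_m$. Then $\pi_m^{-1}\pi_{m+1}$ is a product of reflections of either colour, hence trivial. But if a simple reflection $s_i$ increased the length of $\pi_m$, the next step of the colour of $i$ would change the position. So $\pi_m$ is the longest element, and no limit in \eqref{eq:Qlimit} vanishes.

Finally, $\chi^{-1}F'_m$ is a holomorphic gallery. Its representatives in $B_-$ have torus parts $H_m$, and this forces \eqref{eq:step}.
\end{proof}

\subsection{Walls and tiles}
Call $\phi$ \emph{regular} if no turning point has integer height. For regular $\phi$ and $m\in\Z$, the \emph{wall} $W_m$ is the ray of direction $m$, in the gap containing the height $m$, which starts as follows. If a turning point has height in $(m-1,m+1)$, then $W_m$ starts there. Otherwise it starts at $o$. Let $A_m$ be the value of $S$ at the starting point.

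The walls and the cuts divide $\Sigma$ into closed \emph{tiles} $T_m$, where $T_m$ lies between $W_m$ and $W_{m+1}$. For example, let $\tau$ have height in $(0,1)$. Then $T_0$ is a sector with vertex $\tau$, and the cut from $o$ to $\tau$ separates $T_1$ from $T_{-1}$.

Let $Q$ be admissible. On a regular ray, \eqref{eq:asym} gives
\begin{equation}\label{eq:sizeQ}
|\wh Q_{i,m}|\asymp|\la^{-\omega_i(r)/\kappa}|\,\exp\Re\big(\gamma_{i,m}(S-S(o))\big),
\end{equation}
where $S(o)$ is taken in the gap containing the height $m$. It follows that
\begin{equation}\label{eq:sizec}
\log|\wh c_{i,m}|=\ell_i\Im\big(e^{-\ii\pi m/h}(S-A_m)\big)+O(1).
\end{equation}
This is immediate if $m\pm1$ lie in the same gap. If they are separated by a turning point $\tau$ of height $\vartheta$, then $S(\tau)-S(o)=Le^{\ii\pi(\vartheta\pm1)/h}$ in the two gaps, and the two exponents cancel at $\tau$.

In the first case $\la^{-\alpha_i(r)/\kappa}a_{i,m}$ has a non-zero limit. In the second case \eqref{eq:sizeQ} gives
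\begin{equation}\label{eq:sizea}
|\la^{-\alpha_i(r)/\kappa}a_{i,m}|\asymp\exp\Big(-\ell_iL\sin\frac{\pi(1-|m-\vartheta|)}h\Big).
\end{equation}

\begin{lemma}\label{lem:weyl}
Let $\mc L\in\Op(r)$, and let $\la\to\infty$ on a regular ray. Then $P^{-1}\chi\wh b_m$ is bounded in each of the following cases.
\begin{enumerate}[(a)]
\item $\mc L$ is the ground state, and $s\in T_m$ is fixed.
\item $t$ is fixed, $-\Re t$ is large, and $t$ approaches $o$ in a direction interior to $T_m$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:gallery}(a) it suffices to bound
\[
e^{\gamma_{i,m(i)}S}P^{-1}\Psi_{i,m(i)}\qquad\text{and}\qquad \wh Q_{i,m(i)}^{-1}\,\Xi_iP .
\]
From the given point there is a ray inside $T_m$ with direction in $(m,m+1)$. In case (b) it can be chosen to avoid the poles, as above. Lemma \ref{lem:wkb} on this ray, together with \eqref{eq:chamber} and \eqref{eq:Psi}, bounds the first quantity.

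If $o\in T_m$, the second quantity is bounded at $o$ by \eqref{eq:Xi} and \eqref{eq:sizeQ}. Every point of $T_m$ is reached from $o$ by one segment, or by two segments meeting at a turning point, with directions in $[m,m+1]$. Along them $\Xi_iP$ grows at most like $e^{\gamma_{i,m(i)}S}$, by Lemma \ref{lem:wkb}. If instead $T_m$ is a sector at $\tau$, the bound at $\tau$ follows from the bound for $T_{m+1}$, since $|\wh c_{i,m+1}|\asymp1$ there. We then continue along a segment from $\tau$.
\end{proof}

\section{Comparison with the ground state}\label{sec:comparison}

Let $r$ be dominant and $Q$ admissible. A superscript $0$ refers to the ground state. We normalise $Q$ so that $Q_i/Q_i^0\to1$ off the negative axis. Our goal is Proposition \ref{prop:J}, which provides an almost holomorphic map carrying the gallery of $Q^0$ to that of $Q$. Inside a tile one can take $b_m(b_m^0)^{-1}$. The work consists in crossing the walls, and the rays along which the Bethe roots accumulate.

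\subsection{Frames}
A \emph{frame} is a function $E=b_mu$, where $u\in N_+$ is a rational expression in the $Q_{i,m'}$. The same expression in $Q^0$ defines $E^0$. We put
\[
J_E=E(E^0)^{-1},\qquad\wh E=E\exp(S\,\sigma_m^{-1}X).
\]
Near a cut, $S$ is continued from the side on which $T_m$ lies. For all frames below, $\wh E$ is obtained by putting hats on $b_m$ and on the $Q_{i,m'}$ in $u$.

\begin{definition}
Let $s\in\Sigma$ and let $\phi$ be regular. We write $E\approx E'$ at $(s,\phi)$ if, as $\la\to\infty$ with $s$ and $\phi$ fixed, $\wh E^{-1}\wh E'$ is bounded and differs from $(\wh E^0)^{-1}\wh E'^{\,0}$ by $o(1)$.
\end{definition}

This is an equivalence relation. Below, the entries of $\wh E^{-1}\wh E'$ are sums of monomials in quantities whose ratios to their ground state values tend to $1$. So it is enough to check that each monomial is bounded.

By \eqref{eq:step} we can attach to the wall $W_m$ the frame
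\begin{equation}\label{eq:Em}
E_m=b_{m-1}\xx(c_m)=b_m\xx(-c_m^{-1})\dot s_m^{-1}.
\end{equation}
By \eqref{eq:sizec}, $E_m\approx b_{m-1}$ on and to the right of the oriented line containing $W_m$, and $E_m\approx b_m$ on and to the left of it.

Consider next a cut. A shift of all indices at most exchanges the colours, so we may suppose that its turning point $\tau$ has height $\vartheta\in(-1,1)$. Let $S^\pm$ be the continuations of $S$ from above and from below. Near the cut we use the coordinate
\[
Z=e^{-\ii\pi/h}\big(S^+-S^+(o)\big)=e^{\ii\pi/h}\big(S^--S^-(o)\big).
\]
The cut is the segment from $0$ to $Z_\tau=Le^{\ii\pi\vartheta/h}$. Let $\Diamond$ be a thin rhombus with this segment as its long diagonal. If $\vartheta\in(0,1)$, all three factors in
\begin{equation}\label{eq:cut}
\wh b_{-1}^{-1}\wh b_1=\yy(\wh c_0^{\,-1})\cdot\wh H_{-1}^{-1}\wh H_1\cdot\yy(\wh c_1)
\end{equation}
are bounded on $\Diamond$, by \eqref{eq:sizeQ} and \eqref{eq:sizec}. So $b_{-1}\approx b_1$ there.

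It follows that $b_m\approx b_{m'}$ at every point of $T_m\cap T_{m'}$. At a base point one passes through the adjacent walls and cuts.

\begin{proposition}\label{prop:charts}
Let $\phi_0\in\mathbb R$, and let $s_0$ be either a point of $\Sigma$ other than a base point, or a direction at a base point. There are a frame $E$ and a small triangle $\Delta\subset\Sigma$ with the following properties.
\begin{enumerate}[(a)]
\item $E$ and $E^0$ are holomorphic for large $\la$ in a sector around $\phi_0$.
\item $\Delta$ is a neighbourhood of $s_0$. In the second case this means that the base point is a vertex of $\Delta$ and that $s_0$ points into its interior.
\item For regular $\phi$ near $\phi_0$ and $s\in\Delta\cap T_m$, we have $E\approx b_m$ at $(s,\phi)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The function $b_m$ is holomorphic wherever no $Q_{i,m(i)}$ vanishes, because $F_m$ then lies in the big cell. So $b_m$ satisfies (a) unless $m$ or $m+1$ is the height of a turning point at $\phi_0$.

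If $\phi_0$ is regular, take $b_m$ inside $T_m$, take $E_m$ on $W_m$, and on a cut take the frame $b_m$ of either adjacent tile. If $\phi_0$ is not regular, this rule still works except in the following situation, up to a shift of indices. There is a turning point $\tau$ of height $0$, so that $T_{-1}$ and $T_0$ tend to sectors at $\tau$ as $\phi\to\phi_0$. The point or direction $s_0$ lies in one of these closed sectors, or on the cut of $\tau$, or is any direction at $\tau$.

In this situation $\pm1$ and $\pm2$ are not heights, since $2/k>2$. Hence $b_1$ and $b_{-2}$ satisfy (a), and so do $E_{\pm1}$ by \eqref{eq:Em}. For $\phi$ near $\phi_0$ let $\vartheta$ be the height of $\tau$, which is small. The directions at $\tau$ run from $-h-1$ to $h+1$, and both ends correspond to the cut.

\smallskip\noindent\emph{Case 1: $s_0$ is on neither $W_0$ nor the cut.} Suppose that $s_0$ lies above $W_0$, and take $E=E_1$. Apart from $\tau$, the triangle meets only $T_0$ and $T_1$. Its part in $T_0$ is to the right of the line of $W_1$, and its part in $T_1$ is to the left. So (c) holds. Below $W_0$ take $E_{-1}$.

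\smallskip\noindent\emph{Case 2: $s_0$ is on $W_0$.} Take $E=E_1\xx(-c_0^{-1})=b_0\xx(c_1)\xx(-c_0^{-1})$. Both factors after $b_0$ are bounded in $T_0$. In $T_{-1}$ we have
\[
\wh b_{-1}^{-1}\wh E=\xx(\wh c_0)\,\dot s_0\,\big[\xx(\wh c_0^{\,-1})\xx(\wh c_1)\xx(-\wh c_0^{\,-1})\big],
\]
and $\wh c_0$ is bounded. In a thin sector around $W_0$, \eqref{eq:sizec} gives
\[
|\wh c_1|\le Ce^{-\e|S-S(\tau)|},\qquad|\wh c_0^{\,-1}|\le Ce^{\delta|S-S(\tau)|},
\]
with $\e>0$ fixed and $\delta$ as small as we wish. Every non-constant monomial in the bracket contains a component of $\wh c_1$, so it is bounded.

\smallskip\noindent\emph{Case 3: $s_0$ is on the cut.} For $i\in I_0$ put $a_i=a_{i,-1}+a_{i,1}$. This is a coordinate of $n_{-2}^{-1}n_1$, so it is holomorphic in the sector. By \eqref{eq:sizea} the term $a_{i,1}$ dominates for $\vartheta<0$, and $a_{i,-1}$ dominates for $\vartheta>0$. By (PL), $\la^{-\alpha_i(r)/\kappa}a_i$ tends uniformly to a non-zero limit. In particular $a_i$ has no large zeros in the sector, and $a_i/a_i^0\to1$. We take
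\[
E=b_1\xx(-1/\mf c),\qquad\mf c_i=a_i\,\alpha_i(H_1),
\]
which satisfies (a). On $\Diamond$, \eqref{eq:sizeQ} and \eqref{eq:sizec} give
\begin{gather*}
|\wh{\mf c}_i|\asymp e^{\ell_i\Im Z},\qquad|\wh c_0^{\,-1}|\le Ce^{-\e|Z-Z_\tau|},\\
|\wh c_{i,1}|\asymp e^{\ell_i(\Im Z-\max(0,\Im Z_\tau))},\qquad
|\wh c_{i,-1}|\asymp e^{\ell_i(\Im Z-\min(0,\Im Z_\tau))}.
\end{gather*}
They also show that $D=\wh H_{-2}^{-1}\wh H_1\prod_i\wh{\mf c}_i^{\,-\alpha_i^\vee}$ is bounded. The rhombus is covered by the following parts.

In $T_1$ we have $\Im Z\ge0$. So $1/\wh{\mf c}$ is bounded and $E\approx b_1$.

If $\vartheta>0$, the part between the cut and $W_{-1}$ belongs to $T_{-1}$. There $0\le\Im Z\le\Im Z_\tau$. So $E\approx b_1$, and $b_1\approx b_{-1}$ by \eqref{eq:cut}.

If $\vartheta<0$, the part between the cut and $W_1$ belongs to $T_0$. There $\Im Z_\tau\le\Im Z\le0$, and $\wh b_0^{-1}\wh E$ is the product over $i\in I_0$ of the matrices
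\[
\begin{pmatrix}\wh c_{i,1}&-a_{i,1}/a_i\\ 1&a_{i,-1}/(a_i\wh c_{i,1})\end{pmatrix}.
\]
These are bounded, since $|a_{i,-1}/a_i|\asymp e^{\ell_i\Im Z_\tau}$ by \eqref{eq:sizea}.

The rest belongs to $T_{-2}$, where $\Im Z\le0$. From $n_{-2}^{-1}n_1=\yy(a_{-1})\yy(a_0)\yy(a_1)$ we get
\[
\wh b_{-2}^{-1}\wh E=\big[\yy(\wh c_{-1}^{\,-1})\,\yy(a')\,\yy(-\wh c_{-1}^{\,-1})\big]\,D\,\xx(\wh{\mf c})\,\dot s_1,
\qquad a'_j=\wh c_{j,0}^{\,-1}\prod_{i\sim j}\wh c_{i,-1}.
\]
Here $\wh{\mf c}$ is bounded. Moreover $|\wh c_{i,-1}^{\,\pm1}|\le Ce^{\ell_i|\Im(Z-Z_\tau)|}\le Ce^{\delta|Z-Z_\tau|}$, where $\delta$ is small if $\Diamond$ is thin and $\vartheta$ is small. Every non-constant monomial in the bracket contains a component of $\wh c_0^{\,-1}$, so it is bounded.
\end{proof}

\subsection{Uniform estimates}
Since $w=e^{-ks}$ and $\phi=\arg w+k\Im t$, we can use $(\Im t,w)$ in place of $(s,\phi)$. Replace the points $w=-1$ and $w=\infty$ by their circles of directions. Proposition \ref{prop:charts} then covers the set $w\ne0$ by open \emph{charts}, each with a frame. For every $\delta_0>0$, finitely many charts cover the compact set $|w|\ge\delta_0/4$.

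Put $g=P^{-1}\chi^0$. We write $J\simeq J'$ on a set of pairs $(t,\la)$ if $gJ^{-1}J'g^{-1}\to1$ uniformly on it as $\la\to\infty$.

\begin{lemma}\label{lem:uniform}
Let $|\zeta|\ge1/2$ and let $\la$ be large. On a compact subset of a chart, $g\wh E^0$ is bounded. On a compact subset of the intersection of two charts, $J_E\simeq J_{E'}$.
\end{lemma}
\begin{proof}
It suffices to let $s$ range over a small triangle, having at most one base point as a vertex, and $\phi$ over a small interval. Fix a vertex. On regular rays $g\wh E^0$ is bounded there, by Lemma \ref{lem:weyl}(a) and Proposition \ref{prop:charts}(c). At the vertex $P$ may be replaced by a power of $\la^{\rv}$. The resulting function of $\la$ is holomorphic. It has finite order, because $\chi^0K_0^0$ is polynomial in the $\Psi^0_{i,m}$ and $(K^0_0)^{-1}E^0$ is rational in the $Q^0_{i,m}$. By (PL) the bound is uniform in $\phi$. In the same way, the relation $E\approx E'$ at the vertex holds uniformly for all $\phi$ in the interval.

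Each entry of $\wh E^{-1}\wh E'$, and of its difference from the ground state value, is a function of $\la$ times the exponential of an affine function of $S$. So its modulus is largest at a vertex. By Lemma \ref{lem:wkb}, $g\wh E^0$ has the same form on a tame segment, up to a bounded invertible factor. Its bound thus passes from the vertices to an edge without base points, and then to the segments joining this edge to the opposite vertex. Finally,
\[
gJ_E^{-1}J_{E'}g^{-1}=(g\wh E^0)\,\big(\wh E^{-1}\wh E'\big)\big((\wh E^0)^{-1}\wh E'^{\,0}\big)^{-1}(g\wh E^0)^{-1}\to1 .\qedhere
\]
\end{proof}

Given $t_0$, we now freeze $p_0$ at $t_0$ and use the spectral coordinate
\[
y=p_0^{-h}\big(e^{t_0}+\la e^{\kappa t_0}\big).
\]
We let $t$ vary in the disc $|t-t_0|\le\delta/p_0$, with $\delta$ small and fixed. For $|y|\ge1$ this changes $1+w$ by a factor $1+O(\delta)$, and $p_0+|p|\asymp p_0|y|^{1/h}$. For bounded $y$ it changes $g$ by a bounded left factor.

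\begin{proposition}\label{prop:J}
There are smooth $G$-valued functions $J(\la)$, depending on $t_0$, such that for $t$ in the above disc
\[
\mu=\Ad\big(p_0^{-\rv}\chi^0(t,\la)\big)\big(J^{-1}\de_{\bar y}J\big)
\]
has the following properties.
\begin{enumerate}[(a)]
\item For every $t_0$, $J$ is defined for large $\la$, and \eqref{eq:mu} holds with $\e\to0$ as $\la\to\infty$. Near $\la=\infty$ we have $J\simeq J_E$ in each chart.
\item For $|\Re t_0|$ large, $J$ is defined on $\C$ and $\mu=0$ for $|y|\le1$. Moreover \eqref{eq:mu} holds on $\C$ with $\e\to0$ as $\Re t_0\to\pm\infty$.
\item On a given compact set of $\la$, $J$ takes values in $N_-$ if $-\Re t_0$ is large. If $\Re t_0$ is large, it equals $K_{m-1}(K^0_{m-1})^{-1}$ there, where $m$ is an integer nearest to $\Im t_0/\pi$.
\end{enumerate}
\end{proposition}
\begin{proof}
If $J\simeq J'$ and $\psi$ is a cut-off function, then $J\exp(\psi\log(J^{-1}J'))$ interpolates between $J$ and $J'$. We apply this finitely many times to the holomorphic functions $J_E$. We use fixed cut-offs on the compact set above, evaluated at $t_0$. Their gradients are $O(1/|y|)$. Only the cut-offs contribute to $\bar\de J$, and each contribution carries the logarithm of a transition function. By Lemma \ref{lem:uniform} this proves (a). For (b) and (c) it remains to cover the rest of the $\la$-plane with holomorphic functions equivalent to the $J_E$ on the overlaps.

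\smallskip\noindent\emph{The limit $\Re t_0\to+\infty$.} On $|w|\ge\delta_0/4$ both $\la$ and $\zeta$ tend to infinity, so Lemma \ref{lem:uniform} applies. On the disc $|y|\le2$ we use $J_E$ for any one chart at $w=-1$. The functions of all these charts are equivalent at the turning point. They are therefore equivalent on the disc, where $t$ is within $O(1/p_0)$ of that point.

On the disc $|w|\le\delta_0$ we use the entire frame $K_{m-1}$. Both $K_{m-1}$ and $E_m$ map $(N_+,\dot s_mN_+)$ to $(F_{m-1},F_m)$. Hence $K_{m-1}^{-1}E_m$ involves only positive roots other than the $\alpha_i$ with $i\in I_{m+1}$. Its normalised coordinates are polynomials in the $\wh c_{i,m'}^{\,\pm1}$, so at $S=A_m$ they are $O(\exp(C|\la|^\nu))$ on regular rays, with $C$ independent of the ray.

For small $w$ the direction of $S-A_m$ is within $2/3$ of $m$, and $|S-A_m|\asymp|w|^{-\nu}|\la|^\nu$. By \eqref{eq:chamber}, moving from $A_m$ to $S$ multiplies these coordinates by $O(e^{-\e|S-A_m|})$. So for small $\delta_0$ we have $K_{m-1}\approx E_m$ on the annulus $\delta_0/4\le|w|\le\delta_0$. There $E_m$ is in turn equivalent to the frame of the tile. Thus $K_{m-1}$ is the frame of a chart on the annulus, and Lemma \ref{lem:uniform} applies.

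\smallskip\noindent\emph{The limit $\Re t_0\to-\infty$.} Now $y-\zeta\to0$ for bounded $\zeta$, and Lemma \ref{lem:uniform} applies for $|y|\ge1$. We must treat the disc $|\zeta|<3$.

For every $\phi_0$ there is an $m$ such that $m$ and $m+1$ lie inside one gap. Then $b_m$ is holomorphic in a sector around $\phi_0$, and $o\in T_m$. These frames, and those of the charts at $w=\infty$, are all equivalent at $o$. As in Lemma \ref{lem:uniform}, the corresponding functions $J_E$ are equivalent for $|\zeta|\asymp1$. Since $H_m(H^0_m)^{-1}\to1$, we may replace $J_{b_m}$ by $n_m(n_m^0)^{-1}$. Patching the latter functions with angular cut-offs, we get a smooth $J_-:\C\to N_-$, equal to $1$ for $|\la|\le1$, such that
\[
\big|\Ad(\chi^0)(J_-^{-1}\de_{\bar\la}J_-)\big|\le\e(\la)/|\la|\qquad\text{when }|\zeta|=1 .
\]
Here $\e(\la)$ is bounded and tends to $0$ at infinity.

Choose an entire $G$-valued function $\Gamma(z,\zeta)$ with $\Xi^0_i=e^{\omega_i(r)t}v_i^*\Gamma^{-1}$. Then $\beta=\Gamma^{-1}\chi^0$ lies in $N_-e^{-rt}$, and $\de_t\beta\,\beta^{-1}$ is bounded for bounded $(z,\zeta)$. Since $r$ is dominant, $\Ad\beta$ grows at most polynomially on $\mf n_-$ as $\Re t$ decreases. So at $t=t_0$ the function $\mu_-=\Ad(\beta)(J_-^{-1}\de_{\bar\zeta}J_-)$ satisfies
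\[
|\mu_-|\le C\e(\la)\,\big(1+|\log|\zeta||\big)^h/|\zeta|,\qquad|\zeta|<3 .
\]
Solve $\de_{\bar\zeta}u=u\mu_-$ in this disc, with $u\in N_-$, by applying the Cauchy transform to the root coordinates in order of increasing depth. Each coordinate is bounded by a power of $1+|\log|\zeta||$. By dominated convergence it tends to $0$ as $\Re t_0\to-\infty$, locally uniformly in $\zeta\ne0$. The function $J_-\beta^{-1}u^{-1}\beta$ is holomorphic in the disc and takes values in $N_-$. It is equivalent to $J_-$ on $1\le|y|\le2$, because $\Gamma u\Gamma^{-1}\to1$ there.
\end{proof}

\section{Reconstruction of the oper}\label{sec:inverse}

We keep the assumptions of Section \ref{sec:comparison}. Fix $t$. For all but countably many $\phi$, the point $t$ approaches $o$ in a direction interior to one tile $T_m$ as $\la\to\infty$ on the ray $\arg\la=\phi$.

\begin{definition}
A solution of the problem $\mathrm{RH}(t)$ is an entire function $\chi:\C\to G$ such that $\chi K_0$ has finite order and, on all but countably many of these rays,
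\[
\big(P^{-1}\chi\wh b_m\big)^{\pm1}=O(|\la|^{\eta/h}).
\]
\end{definition}

\begin{proposition}\label{prop:RH}
A solution of $\mathrm{RH}(t)$ is unique up to a constant left factor in $B_+$. It exists for $t$ outside a discrete subset of $\C$, and near every $t_0$ it can be chosen meromorphic in $t$.
\end{proposition}
\begin{proof}
Let $R$ be the quotient of two solutions. By (PL), $R^\sharp=O(|\xi|^{2\eta})$, so $R^\sharp$ is holomorphic at infinity. By Lemma \ref{lem:sharp} and Liouville's theorem, $R$ is a constant in $B_+$.

Fix $t_0$. In Proposition \ref{prop:J}(a), cut $\mu$ off so that it vanishes on a large disc, and let $R$ be given by Lemma \ref{lem:dbar}. The function
\begin{equation}\label{eq:Omega}
\Omega(t,\la)=\wt R\,\chi^0J^{-1},\qquad\wt R=p_0^{\rv}Rp_0^{-\rv},
\end{equation}
is holomorphic for $t$ near $t_0$ and large $\la$. It satisfies the growth conditions of $\mathrm{RH}(t)$, because
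\[
P^{-1}\Omega\wh b_m=(P^{-1}\wt RP)\,(gJ^{-1}J_Eg^{-1})\,(g\wh E^0)\,(\wh E^{-1}\wh b_m).
\]
The last factor is bounded on a small triangle in $T_m$ with vertex $o$, as it is bounded at the vertices. The same formula, with $K_0$ in place of $\wh b_m$, shows that $\Omega K_0$ has finite order.

By the argument for uniqueness, $\mathrm{RH}(t)$ is solvable if and only if there is a factorisation $\Omega=\Omega_-\chi$, with $\chi$ entire and $\Omega_-=1+O(1/\la)$ holomorphic near infinity. This is a Birkhoff factorisation on a large circle. In the faithful module it exists if and only if a Toeplitz operator is invertible \cite{CG}. That operator is Fredholm of index zero and holomorphic in $t$. The factors lie in $G$, by Liouville's theorem applied to the tensors defining $G$. By the analytic Fredholm theorem, near $t_0$ the problem is either never solvable, or solvable off a discrete set with factors meromorphic in $t$.

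For $|\Re t_0|$ large no cut-off is needed, by Proposition \ref{prop:J}(b). Then $\Omega$ is entire in $\la$ and is itself a solution. Since $\C$ is connected, the second alternative holds everywhere.
\end{proof}

\begin{proposition}\label{prop:oper}
The solutions of $\mathrm{RH}(t)$ can be normalised so that they solve an operator $\mc L_Q\in\Op(r)$. This operator depends only on $Q$, and all its solutions are meromorphic in $t$.
\end{proposition}
\begin{proof}
\emph{The form of the operator.} Give $\la^j\mf g_\alpha$ the degree $jh-\Ht\alpha$. Put $\mc A^0=-\de_t\chi^0(\chi^0)^{-1}$. By \eqref{eq:Omega},
\[
-\de_t\Omega\,\Omega^{-1}=\Ad(\wt R)\big(\mc A^0-\wt R^{-1}\de_t\wt R\big).
\]
After conjugation by $\xi^{-\rv}$, the term $\wt R^{-1}\de_t\wt R$ is $O(|\xi|^{2\eta})$ by Cauchy's estimate in $t$, and the whole expression is $O(|\xi|^{1+2\eta})$. So its Laurent series has only terms of degree at most $1$. The part of degree $1$ is $\sum\psi_if_i+\la\psi_0e_\theta$, with coefficients holomorphic in $t$. Write $\theta=\sum\theta_i\alpha_i$. Evaluating an invariant polynomial of degree $h$ which does not vanish at $\Lambda$, we get $\psi_0\prod\psi_i^{\theta_i}=e^{\kappa t}$. In particular no $\psi_i$ vanishes.

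All terms of $\log\Omega_-$ have negative degree. So $-\de_t\chi\,\chi^{-1}$ has the same part of degree $1$ and no higher terms. Being entire in $\la$, it equals $\sum\psi_if_i+\la\psi_0e_\theta$ plus a meromorphic $\mf b_+$-valued function of $t$. A holomorphic gauge in $H$ makes all $\psi_i$, $i\in I$, equal to $1$. The Drinfeld--Sokolov gauge in $N_+$ \cite{DS}, which is a differential polynomial in the coefficients, then gives the form \eqref{eq:oper} with $V$ meromorphic in $t$. This canonical form is unique in its $B_+$-gauge class. By Proposition \ref{prop:RH}, $V$ is therefore well defined on the whole $t$-plane, and all solutions are meromorphic. Another choice of $n_0$, or of the constants in $Q$, multiplies $\chi$ on the right by a function of $\la$ and does not change $V$.

\smallskip\noindent\emph{Periodicity.} If $\chi(\la)$ solves $\mathrm{RH}(t+2\pi\ii)$, then $\chi(q\la)\mc M(\la)$ solves $\mathrm{RH}(t)$ by \eqref{eq:shift}. Hence $V$ is a meromorphic function of $z\in\C^*$.

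\smallskip\noindent\emph{The points $0$ and $\infty$.} Let $\Re t_0\to\pm\infty$ with $|\Im t_0|\le\pi$, and take $\chi=\Omega$. Use the variable $p_0(t-t_0)$ and the constant gauge $p_0^{\rv}$. This replaces $V^j$ by $p_0^{-j-1}V^j$, and the ground state has bounded coefficients for $|y|\le2$. By Proposition \ref{prop:J}(b), Lemma \ref{lem:dbar} and the maximum principle, $R\to1$ uniformly for $|y|\le2$ and $p_0|t-t_0|\le\delta$. So the coefficients of the new operator differ from those of the ground state by $o(1)$, and the gauge to the canonical form is $1+o(1)$. Thus
\[
V^j-(V^0)^j=o(p_0^{\,j+1}),\qquad 1\le j\le h-1 .
\]
As $z\to0$ this gives $V\to V^0$. As $z\to\infty$ it gives $V=o(|z|^{h/(h+1)})$. Since $V$ is single valued, both singularities are removable. So $V$ is rational and $\mc L_Q\in\Op(r)$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\mf g$ be simply laced, $k\in(0,1)$, and $r$ dominant. The map $\mc L\mapsto Q(\mc L)$ is a bijection from $\Op(r)$ onto $\BA(r)$. Its inverse is $Q\mapsto\mc L_Q$.
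\end{theorem}
\begin{proof}
Let $\mc L\in\Op(r)$. By Proposition \ref{prop:direct} and Lemma \ref{lem:gallery}(b), $\chi K_0$ has finite order. By Lemma \ref{lem:weyl}(b), $\chi$ solves $\mathrm{RH}(t)$ for $Q(\mc L)$ when $-\Re t$ is large. Hence $\mc L=\mc L_{Q(\mc L)}$.

Conversely, let $Q$ be admissible, and let $\chi$ be the solution of $\mc L_Q$ constructed above. It is unique up to the centre of $G$. Let $\Xi_i$ and $\Psi_{i,m}$ be the distinguished solutions of $\mc L_Q$, and fix $\la$.

As $\Re t\to-\infty$ we have $\chi=(1+o(1))\chi^0J^{-1}$ up to the centre, with $J\in N_-$ by Proposition \ref{prop:J}(c). By \eqref{eq:Xi}, $v_i^*\chi^{-1}$ is a constant multiple of $\Xi_i$.

As $\Re t\to+\infty$ on $\Im t=\pi m$, Proposition \ref{prop:J}(c) gives $J^{-1}b_mv_i=b_m^0v_i$ for $i\in I_m$. So $\chi b_mv_i$ is $\Psi^0_{i,m}$ multiplied by a matrix of polynomial growth in $z$. It is therefore subdominant, hence proportional to $\Psi_{i,m}$. The factor is entire and has no zeros, since neither vector vanishes.

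Now $v_i^*\chi^{-1}\cdot\chi b_mv_i=Q_{i,m}$. So $Q_i/Q_i(\mc L_Q)$ is an entire function of finite order without zeros. It has a finite non-zero limit on all rays but one, so it is constant.
\end{proof}

\begin{corollary}\label{cor:regular}
All singularities in $\C^*$ of an oper in $\Op(r)$ are regular. For dominant $r$, the oper is determined by the zeros of its $Q$ functions, counted with multiplicity.
\end{corollary}
\begin{proof}
We may take $r$ dominant. The oper is of the form $\mc L_Q$, so its solutions are meromorphic. Two admissible tuples with the same zeros are proportional, by the last step of the proof above.
\end{proof}

\begin{example}\label{ex:triple}
Let $\mf g=\mf{sl}_2$ and $k=1/2$. With $z$ proportional to $x^4$, the Schr\"odinger operator with potential
\[
-\frac{15}{16}x^2+\frac{21}{16x^2}-6\,\de_x^2\log(x^4-1)
\]
takes the form \eqref{eq:oper}. At $x=1$ the leading term is $6(x-1)^{-2}$, and the coefficients of $(x-1)^{-1}$, $(x-1)$ and $(x-1)^3$ vanish. By the criterion of \cite{DG} the monodromy is trivial for all energies. The singularity corresponds to $2\theta^\vee$ instead of $\theta^\vee$. By Theorem \ref{thm:main}, the resulting element of $\BA(r)$ comes from no oper in $\Op(r)$ which satisfies Assumption 3 of \cite{MR}.
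\end{example}

\section{Generic momenta and solutions with finitely many holes}\label{sec:generic}

\subsection{The Weyl group}
We call $r$ \emph{generic} if $(\omega-\omega')(r)\notin\Z+k\Z$ for any two distinct weights $\omega,\omega'$ of a fundamental module. An oper in $\Op(r)$ then has a Frobenius solution $\chi=\Gamma(z,\zeta)e^{-rt}$, unique up to $H$; see \cite[Section 5]{MR}. Whether or not $r$ is dominant, we define its $Q$ functions by taking $\Xi_i=v_i^*\chi^{-1}$. As $r$ runs over a Weyl orbit we obtain the functions $Q_\sigma$ of \cite{MR}. Passing from $r$ to $s_ir$ changes only $Q_i$. It replaces $Q_{i,m}$ by the coefficient $u_{i,m}Q_{i,m}$ of $f_iv_i$ in $\chi^{-1}\Psi_{i,m}$, and \eqref{eq:QQ} holds.

\begin{proposition}\label{prop:reflection}
Let $r$ be generic and $Q$ admissible. For each $i$, equation \eqref{eq:QQ} has a unique meromorphic solution with
\begin{equation}\label{eq:equiv}
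u_{i,m+2}(q\la)=e^{-2\pi\ii\alpha_i(r)}u_{i,m}(\la).
\end{equation}
Replacing $Q_{i,m}$ by $u_{i,m}Q_{i,m}$ gives a bijection from $\BA(r)$ onto $\BA(s_ir)$.
\end{proposition}
\begin{proof}
By genericity and Laurent expansion, the equation
\begin{equation}\label{eq:homog}
u(q\la)=e^{-2\pi\ii\alpha_i(r)}u(\la)
\end{equation}
has no non-zero holomorphic solution on any annulus centred at $0$. This gives uniqueness.

For existence start from the $u_{i,m}$ of Lemma \ref{lem:bethe}. By changing $n_0$ we can add to them any common entire function. Fix $m$, and a large closed sector which avoids the ray along which the zeros of $Q_{i,m}$ accumulate. This sector and its rotation by $q$ cover a neighbourhood of infinity. We consider $u_{i,m}$ on the first and $u_{i,m+2}$ on the second. Put $\nu_i=\alpha_i(r)/\kappa$. By \eqref{eq:sizea} and (PL), $\la^{-\nu_i}a_{i,m+1}$ has a limit on each component of the overlap.

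Split the cocycle $a_{i,m+1}$ by a Cauchy integral. After subtracting an entire function, we may then assume that both functions have polynomial growth. By \eqref{eq:shift} the difference of the two sides of \eqref{eq:equiv} is entire, hence a polynomial. Genericity allows us to remove it by adding a polynomial.

Let $\mc N_l$ be the maximum of $|\la^{-\nu_i}u|$ for these two functions on $2^l\le|\la|\le2^{l+1}$. Suppose that $\mc N_l$ is unbounded. Since it grows at most geometrically, there is a subsequence with $\mc N_l\to\infty$ and $\mc N_{l\pm1}\le C\mc N_l$. Rescale $\la$ by $2^l$ and divide by $2^{l\nu_i}\mc N_l$. Along a further subsequence the two functions converge to a single non-zero solution of \eqref{eq:homog}, which is impossible.

So $x^{-\nu_i}u_{i,m}(x\la)$ is a normal family as $x\to+\infty$. Two limit points differ by a solution of \eqref{eq:homog}, so the limit exists. It is then a multiple of $\la^{\nu_i}$. The multiple is not zero, because $\la^{-\nu_i}a_{i,m+1}$ has a non-zero limit on some ray. This is \eqref{eq:asym} for $s_ir$.

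The new tuple solves the Bethe Ansatz: its gallery is the old one, multiplied on the left by a lift of $s_i$. By uniqueness, a second reflection returns $-Q_i$.
\end{proof}

These bijections commute with the maps $\mc L\mapsto Q(\mc L)$, by the uniqueness in Proposition \ref{prop:reflection}. Starting from a dominant element of the Weyl orbit, Theorem \ref{thm:main} gives the following result.

\begin{theorem}\label{thm:generic}
For every generic $r$, the map $\mc L\mapsto Q(\mc L)$ is a bijection from $\Op(r)$ onto $\BA(r)$.
\end{theorem}

\subsection{Holes}
The zeros of $\Theta_i$ are the solutions of the $i$-th Bethe equation which are not accounted for by roots of $Q_i$. We say that $Q$ has \emph{finitely many holes} if each $\Theta_i$ has finitely many zeros in some sector around the negative axis.

\begin{theorem}\label{thm:holes}
Let $Q$ be a non-degenerate tuple of entire functions of finite order, such that all $\Theta_i$ are entire. Suppose that $Q$ has finitely many holes and that
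\begin{equation}\label{eq:growth}
\log Q_i(\la)=M_i\Phi(\la)+o(|\la|^{\nu'}),\qquad\nu'=\min(\nu,1/\kappa),
\end{equation}
uniformly in closed subsectors of $|\arg\la|<\pi$. Then $Q\in\BA(r')$ for a unique $r'$, and $r'-r$ is a coweight. If $r$ is generic, or if $r'$ is dominant, then $Q=Q(\mc L)$ for a unique $\mc L\in\Op(r')$, up to constant factors.
\end{theorem}
\begin{proof}
For $|\Im u|<\pi$ and $\Re u$ large put
\[
Y_i(u)=\log Q_i(e^u)-M_i\Phi(e^u)+\omega_i(r)u/\kappa=o(e^{\nu'\Re u}).
\]
By the assumption on holes, the function
\[
G_i(u)=\log\frac{\Theta_i}{Q_{i,-2}Q_{i,2}}(-e^u)-\alpha_i(r)u/\kappa
\]
is holomorphic in a half-strip $|\Im u|<3\delta$. By the Borel--Carath\'eodory inequality it grows at most exponentially for $|\Im u|\le\delta$. On the lines $\Im u=\mp\delta$ one term of $\Theta_i$ dominates, as in \eqref{eq:sizea}. With $\mathsf B=2-C$ we get there
\[
G(u)=\mathsf BY(u\pm\ii\pi\kappa)-Y(u\pm\ii\pi)-Y(u\pm\ii\pi(\kappa-k))+2\pi\ii\,\mathbf n^\pm ,
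\]
with $\mathbf n^\pm\in\Z^I$, up to errors which decay faster than every exponential.

For $|b|\le\pi-\delta$ let $\wh Y_b(x)=\int_{u_0+\ii b}^{\infty+\ii b}Y(u)e^{-xu}du$, where $u_0$ and $\Re x$ are large. Moving the half-line changes such a transform by an integral over a vertical segment, which is entire in $x$. Transforming the two relations and subtracting gives
\[
2\ii\sin(\pi\kappa x)\big(\mathsf B-2\cos\pi kx\big)\wh Y_b(x)=\frac{2\pi\ii(\mathbf n^--\mathbf n^+)}x+\text{an entire function}.
\]
In vertical strips the right side is $O(e^{\pi|\Im x|}|e^{-\ii bx}|/|x|)$. Since $\kappa+k=1$, the function $e^{\ii bx}\wh Y_b(x)$ is meromorphic, and is $O(1/|x|)$ as $|\Im x|\to\infty$ in such strips.

The eigenvalues of $\mathsf B$ lie in $[-2\cos\frac\pi h,2\cos\frac\pi h]$. So the factor on the left is singular only at $x=0$, where it has a simple zero, and at real points with $|x|\ge\nu'$. Move the contour of the inverse transform to $\Re x=-\nu'/2$. By Plancherel's theorem the remainder, multiplied by $e^{\nu'u/2}$, is square integrable on horizontal half-lines, uniformly in $b$. Being holomorphic, the remainder tends to $0$. The poles $x\ge\nu'$ contribute nothing, since $Y=o(e^{\nu'\Re u})$. As $\delta$ is arbitrarily small, we obtain
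\[
Y(u)=\mathbf yu+\mathrm{const}+o(1),\qquad|\Im u|<\pi .
\]
The residue at $0$ shows that $\kappa C\mathbf y=\mathbf n^+-\mathbf n^-$.

Define $r'$ by $\omega_i(r')=\omega_i(r)-\kappa\mathbf y_i$. It is the only momentum for which \eqref{eq:asym} holds, and $\alpha_i(r'-r)\in\Z$. Replacing $r$ by $r'$ changes each $\Theta_i$ at most by a sign. By Lemma \ref{lem:bethe}, $Q\in\BA(r')$. If $r$ is generic, so is $r'$. Theorems \ref{thm:main} and \ref{thm:generic} conclude the proof.
\end{proof}

\begin{remark}
Let $k>1/h$, so that $\nu'=\nu<1$. Then \eqref{eq:growth} holds if $Q_i$ is the canonical product over a sequence of roots $\la^*$ with $\arg(-\la^*)\to0$ which obeys the Weyl law
\[
\#\{\la^*:|\la^*|\le x\}\sim\pi^{-1}M_i\,\Phi(1)\sin(\pi\nu)\,x^\nu ;
\]
compare \cite[Lecture 12]{Le}. The hypotheses of Theorem \ref{thm:holes} then concern only the Bethe roots. For $\mf{sl}_2$ they hold, after a rescaling of $\la$, for the solutions studied in \cite{CM2}. Here the roots need not be real and the momentum need not be large.
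\end{remark}

\end{document}
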